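\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newtheorem*{example}{Example}
\newtheorem*{definition}{Definition}
\newcommand{\set}[1]{\left\{#1\right\}}
\def\NN{\mathbb N}\def\ZZ{\mathbb Z}\def\RR{\mathbb R}\def\QQ{\mathbb Q}
\def\EE{\mathbb E}\def\PP{\mathbb P}
\def\cM{\mathcal M}\def\cQ{\mathcal Q}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cC{\mathcal C}\def\cG{\mathcal G}\def\cW{\mathcal W}
\def\eps{\varepsilon}
\DeclareMathOperator{\dep}{dep}

\begin{document}

\title{Optimal errors of expansions in algebraic bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be an algebraic number between $1$ and the golden ratio which is not a root of a nonzero polynomial with coefficients $0,\pm1$. We prove an asymptotic formula, uniform in $x$, for the number of sums $\sum_{i=1}^n c_iq^{-i}$, $c_i\in\set{0,1}$, that approximate $x$ with a prescribed normalized error. The Bernoulli convolution in base $q$ has a continuous density, positive inside its support. The smallest normalized error tends to zero at every interior point, and so do the gaps between sums of distinct powers of $q$.
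\end{abstract}

\maketitle

\section{Introduction}\label{s1}

In base $2$ the sums $\sum_{i=1}^n c_i2^{-i}$ with digits $0$ and $1$ are equally spaced. The truncated binary expansion of $x$ is therefore the best approximation from below, and its error is usually of order $2^{-n}$. In a base $1<q<2$ the corresponding sums are much more crowded, although the error of R\'enyi's greedy expansion \cite{Re} is still usually of order $q^{-n}$. Dajani, de Vries, Komornik and Loreti \cite{DDKL} proved that, outside a countable set of bases, almost no number has an expansion which is best at every step.

Our aim is to describe the errors that can be achieved at a \emph{given} step, for \emph{every} $x$. Fix $q\in(1,2)$, and put $J:=[0,1/(q-1)]$ and $G:=(1+\sqrt5)/2$. The \emph{normalized error} of $c\in\set{0,1}^n$ at $x$ is
\[
\theta_n(x,c):=q^n\Bigl(x-\sum_{i=1}^n\frac{c_i}{q^i}\Bigr).
\]
It belongs to $J$ if and only if $c$ is the beginning of an expansion of $x$. Let $\mathcal N_n(x,I)$ be the number of $c$ with $\theta_n(x,c)\in I$. For $x\in J$, the \emph{optimal error} $\theta_n^*(x)$ is the smallest nonnegative value of $\theta_n(x,c)$.

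Two classical objects are involved. The \emph{Bernoulli convolution} $\nu_q$ is the law of $\sum_{i\ge1}c_iq^{-i}$ for independent fair digits. The \emph{spectrum} $0=y_0<y_1<\cdots$ consists of the finite sums of distinct powers $1,q,q^2,\ldots$. Erd\H os, Jo\'o and Komornik \cite{EJK} asked for which $q$ we have $y_{k+1}-y_k\to0$. There are two known obstructions.

\begin{example}
If $q>G$, then $(01)^\infty$ is the only expansion of $x=1/(q^2-1)$, so that $\theta_n^*(x)\not\to0$. Moreover, $y_{k+1}-y_k=1$ infinitely often for $q\ge G$ \cite{EJK}. If $q$ is a Pisot number, then the gaps are bounded away from zero \cite{Ga}.
\end{example}

We say that $q$ \emph{has no overlaps} if it is not a root of a nonzero polynomial with coefficients $0,\pm1$. This holds for every algebraic number in $(1,2)$ which is not an algebraic unit, for instance for $8/5$, $\sqrt{5/2}$ and $\sqrt[3]4$.

\begin{theorem}\label{t1}
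Let $q\in(1,G)$ be an algebraic number with no overlaps.
\begin{itemize}
\item[\rm(i)] The measure $\nu_q$ has a continuous density $F$, which is positive in the interior of $J$.
\item[\rm(ii)] For every bounded interval $I$ we have, uniformly in $x\in\RR$,
\[
\lim_{n\to\infty}(q/2)^n\,\mathcal N_n(x,I)=|I|\,F(x).
\]
\item[\rm(iii)] We have $\theta_n^*\to0$ locally uniformly in the interior of $J$, and $y_{k+1}-y_k\to0$.
\end{itemize}
\end{theorem}

Following work of Erd\H os and Komornik \cite{EK}, the gaps were shown to tend to zero for $q\le2^{1/3}$ by Akiyama and Komornik \cite{AK}, and for $q<\sqrt2$ with $q^2$ not Pisot by Feng \cite{Fe}. Sidorov and Solomyak \cite{SS} pointed out that no example was known in $(\sqrt2,G)$. Feng and Sidorov \cite{FS} proved that $\mathcal N_n(x,J)$ grows exponentially at interior points if $q<G$. For almost every $q<\sqrt2$, positivity of the density is proved in \cite{JSS}, and equidistribution of the errors at almost every point in \cite{Ke}.

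Kittle and Kogler \cite{KK} recently obtained continuous densities for algebraic bases that are close to $1$ in terms of their Mahler measure. Cheng, Fang, Ma and Zhang \cite{C1,C2} proved that for algebraic $q$ with no overlaps $\nu_q$ has a density in every $L^p$, $p<\infty$, leaving boundedness open. For $q<\sqrt2$ their theorem gives continuity, by separating the even and the odd powers. The same separation underlies the results on gaps, and it is not available above $\sqrt2$.

In Section~\ref{s2} we prove a uniform version of a theorem of Shmerkin \cite{Sh}. In Section~\ref{s3} we count the numbers $\xi$ for which most terms $\xi q^j$ are close to integers. The use of the Subspace Theorem and of randomly shifted copies for this purpose appears in \cite{C1,C2}, and Proposition~\ref{p6} is a variant of their square estimate; we do not use their results. In Section~\ref{s4} we derive an entropy inequality for arbitrary random words. In Section~\ref{s5} we prove Theorem~\ref{t1} by applying it to two expansions of $x$ that differ in few digits. These are produced as in the Elias bound of coding theory \cite{MS}.

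\section{Random words}\label{s2}

From now on $q$ is as in Theorem~\ref{t1}, and $\chi:=\log q$. The letters $c,C$ denote positive constants that may change from line to line. An \emph{$l$-interval} is a set of integers $[il,(i+1)l)$. We denote by $\cQ_m$ the partition of $\RR$ into \emph{cells} $[iq^{-m},(i+1)q^{-m})$. Shannon entropy is denoted by $H$, and differential entropy by $h$.

A \emph{word} $w$ on a finite set of integers assigns a digit $w_j\in\set{0,1}$ to each element. Its restriction to $I$ is $w_I$, with \emph{value} $X_I:=\sum_{j\in I}w_jq^j$; the value of the whole word is $X$. Since $q$ is algebraic and has no overlaps, distinct words on $[0,n)$ have values at distance at least $C^{-n}$ \cite{Ga}. For a random word on $[m,m+n)$ we set
\[
\cM(w):=q^n\sup_x\PP(x\le q^{-m}X\le x+1).
\]

\begin{proposition}\label{p1}
Let $\mathcal A$ be a finite family of probability laws on $\set{0,1}^L$ whose atoms are at most $q^{-L}$. Then $\log\cM(w)\le o(n)$, uniformly over all words $w$ of length $n$ made of independent blocks with laws in $\mathcal A$.
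\end{proposition}

\begin{proof}
For $\mathbf a\in\mathcal A^{\ZZ}$ let $m_k(\mathbf a)$ be $\log\cM$ of the word with block laws $\mathbf a_0,\ldots,\mathbf a_{k-1}$, the first block being the most significant. Then $m_k+C$ is a continuous subadditive cocycle. By the subadditive variational principle \cite{Sc}, $\gamma:=\lim k^{-1}\max m_k$ equals $\lim k^{-1}\int m_k$ for some ergodic measure. By the Jewett--Krieger theorem \cite{Kr}, this system has a compact, zero-dimensional, uniquely ergodic model. There $\mathbf a_0$ agrees with a continuous function $\Delta$ outside a set of measure $\eps$. Changing one block law changes $m_k$ by at most $L\log2$.

We apply \cite[Theorem 1.11]{Sh}. Suppose that the digit laws $\Delta$ of a nonatomic random series with ratio $q^{-L}$ depend continuously on the point of a uniquely ergodic system and have boundedly many atoms, and that the partial sums are distinct and exponentially separated. Then for $p>1$ its $L^p$ dimension is
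\[
\min\set{1,\frac{\int\log\|\Delta\|_p^p}{(1-p)L\chi}},
\]
and the limit defining the dimension is uniform. In our case this equals $1$, so intervals of length $\rho$ have mass at most $\rho^{1-1/p-o(1)}$. Thus $\gamma\le\eps L\log2+L\chi/p$ for all $\eps$ and $p$.
\end{proof}

If $w$ is a random word on $[0,n)$ and $\varphi(\xi):=\EE e^{2\pi i\xi X}$, then for every unit interval $I$
\begin{equation}\label{1}
\sum_{Q\in\cQ_n,\ Q\cap I\ne\emptyset}\sup_Q|\varphi|^2\le C\cM(w).
\end{equation}
Indeed, Fej\'er's kernel bounds the integrals of $|\varphi|^2$ and $|q^{-n}\varphi'|^2$ over any unit interval by $Cq^{-n}\cM(w)$, and $\sup_Q|\varphi|^2\le\int_Q(q^n|\varphi|^2+2|\varphi\varphi'|)$.

\section{Frequencies of small cost}\label{s3}

Let $P(z)=a_0+\cdots+a_dz^d$ be the primitive minimal polynomial of $q$, and put $\eta:=1/(4\sum|a_i|)$. Writing $\|t\|$ for the distance from $t$ to $\ZZ$, we define the \emph{cost} of $\xi\in\RR$ on a set $I$ of integers by
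\[
T_I(\xi):=\sum_{j\in I}\|\xi q^j\|^2 .
\]
We call $j$ a \emph{break} of $\xi$ if $\|\xi q^j\|\ge\eta$. Let $A_j$ be an integer nearest to $\xi q^j$. The integers $E_j(\xi):=\sum_ia_iA_{j+i}$ are bounded, and $E_j=0$ if $\|\xi q^{j+i}\|<2\eta$ for $0\le i\le d$.

\begin{proposition}\label{p2} There is an integer $K_0\ge4$ such that the following statements hold.
\begin{itemize}
\item[\rm(i)] If $1/q\le|\xi|\le2$ and $l\ge l_0(M)$, then $\|\xi q^j\|\ge2\eta$ for at least $M$ integers $j\in[l,K_0l)$.
\item[\rm(ii)] If $l$ is large, $|\xi|,|\xi'|\le l$ and $E_j(\xi)=E_j(\xi')$ for $l\le j<(K_0-1)l$, then $|\xi-\xi'|\le Cq^{-l}$.
\item[\rm(iii)] If $S\subset\ZZ$ is periodic and contains $d$ consecutive integers, then $T_I\le C_S(T_{I\cap S}+1)$ for all intervals $I$.
\end{itemize}
\end{proposition}

\begin{proof}
Normalize the absolute values of $\QQ(q)$ in the usual way, so that the product formula holds, and let $v_0$ be the given real place. There is a place $v_1\ne v_0$ with $|q|_{v_1}>1$. Otherwise, taking norms, the $2^n$ values of the words on $[0,n)$ would be $n^{1-d}$-separated, which is impossible because $q<2$. Choose $K_0$ with $|q|_{v_1}^{K_0-2}>q^2$, and put $L:=(K_0-2)l$.

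The coefficients $b_i$ of $P(z)/(z-q)$ are algebraic integers. The numbers $B_j:=\sum_ib_iA_{j+i}$ satisfy $B_{j+1}=qB_j+E_j$. At $v_0$ we have $B_j=\xi P'(q)q^j+O(1)$. At all other places $B_j$ is bounded, since $q$ is a root of each nontrivial conjugate of $P(z)/(z-q)$. Hence
\begin{equation}\label{2}
\Bigl|B_l+\sum_{i=0}^{L-1}E_{l+i}q^{-i-1}\Bigr|_{v_1}=|q^{-L}B_{l+L}|_{v_1}\le Cq^{-2l}.
\end{equation}
In case (ii) the product formula now gives $B_l(\xi)=B_l(\xi')$, and the assertion follows.

For (i) we use the following consequence of the Subspace Theorem \cite[Theorem 2]{Ev}. Let $\Sigma$ be a finite set of places containing $v_1$ and the infinite places. If $x_0,\ldots,x_r$ are algebraic integers of $\QQ(q)$ with no vanishing subsum, all of whose conjugates have modulus at most $R$, then
\[
|x_0+\cdots+x_r|_{v_1}\prod_{i}\prod_{v\in\Sigma}|x_i|_v\ge c(r,\eps,\Sigma)R^{-\eps}\max_i|x_i|_{v_1}.
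\]
Let $\Sigma$ contain the divisors of $a_0a_d$. If (i) fails, then the sum in \eqref{2} has at most $(d+1)M$ nonzero terms besides $B_l$. For large $l$ no vanishing subsum contains $B_l$, as we see at $v_0$. Remove the vanishing subsums and multiply by $a_0^L$. Since $\prod_{v\in\Sigma}|B_l|_v\le Cq^l|B_l|_{v_1}$, we obtain $q^{-l}\ge c(M,\eps)C^{-\eps l}$. This is false for small $\eps$ and large $l$.

For (iii) let $\ell>d$ be a period. It suffices to write $q^d,\ldots,q^{\ell-1}$ as integer combinations of $q^i$ and $q^{\ell+i}$, $0\le i<d$. This is possible if the coefficient vectors of $z^iP(z)$, $0\le i<\ell$, restricted to $[d,\ell)$, generate $\ZZ^{\ell-d}$. They do, because modulo every prime they contain a triangular basis.
\end{proof}

We will use (i) in the following form.
\begin{itemize}
\item[$(*)$] If $q^{-t-1}\le|\xi-\xi'|\le2q^{-t}$ and $l\ge l_0(M)$, then $\xi$ and $\xi'$ have together at least $M$ breaks in $t+[l,K_0l)$.
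\end{itemize}

\begin{definition}
Fix $s_1$ with $q^{s_1}\ge2$, and let $s\ge s_1$. A \emph{tree of height $D$} in a finite set $\Omega\subset\RR$ is a nested family of nonempty sets $\Omega_\sigma\subset\Omega$, indexed by the binary words of length at most $D$, with the following property: $\Omega_{\sigma0}$ and $\Omega_{\sigma1}$ are at a distance $\Delta_\sigma>0$ and have diameters at most $q^{-s}\Delta_\sigma$. The largest possible height is the \emph{depth} $\dep_s\Omega$. We write $\dep:=\dep_{s_1}$.
\end{definition}

\begin{proposition}\label{p3}
Let $\Omega$ be a $q^{-n}$-separated set of diameter at most $1$ on which $T_{[0,n)}\le T$, and let $\eps>0$.
\begin{itemize}
\item[\rm(i)] If $s\ge s(\eps)$, then $\dep_s\Omega\le\eps T+1$.
\item[\rm(ii)] Let $\Lambda\ge1$. Suppose that for each $s$-interval $W=[m,m+s)$ a function $\omega_W:\RR\to[0,1]$ is given, and that $\sum_Q\sup_Q\omega_W\le\Lambda$ when $Q$ runs over the cells of $\cQ_{m+s}$ meeting any interval of length $q^{-m}$. Then
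\[
\sum_{\xi\in\Omega}\ \prod_{W\subset[0,n+3s)}\omega_W(\xi)\le e^{\eps T}(C_\eps\Lambda^3)^{\dep_s\Omega+1},
\]
where $C_\eps$ does not depend on $s$.
\item[\rm(iii)] $\log|\Omega|\le\eps T+C_\eps(\dep\Omega+1)$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $s\ge K_0l_0(M)$ and $q^{-t-1}<\Delta_\sigma\le q^{-t}$. By $(*)$, in one of the sets $\Omega_{\sigma0},\Omega_{\sigma1}$ every element has at least $M/2$ breaks in $[t,t+s)$. Descend the tree through such sets. The intervals obtained are disjoint, and all but the last lie in $[0,n)$. Hence $\dep_s\Omega\le2T/(\eta^2M)+1$.

(ii) For each nonempty $\Omega'\subset\Omega$ choose a subset of the same depth and of minimal diameter, and call one of its points the \emph{centre} of $\Omega'$. A subset of $\Omega'$ at distance at least $\rho>0$ from the centre, and of diameter at most $q^{-s}\rho/2$, has smaller depth than $\Omega'$. Otherwise the two subsets would form a higher tree.

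Given $\xi\in\Omega$, put $\Omega_0:=\Omega$ and let $\xi_i$ be the centre of $\Omega_i$. Stop if $\xi=\xi_i$. Otherwise define $t_i\in[0,n]$ by $q^{-t_i-1}<|\xi-\xi_i|\le q^{-t_i}$, and put $m_i:=s\lfloor t_i/s\rfloor$. Let $\Omega_{i+1}$ consist of the points of $\Omega_i$ that give the same $t_i$ and lie in the same cells of $\cQ_{m_i+s}$, $\cQ_{m_i+2s}$ and $\cQ_{m_i+3s}$ as $\xi$. Then $t_{i+1}\ge m_i+3s$. The depth decreases at each step, so there are at most $D:=\dep_s\Omega$ steps.

Let $r_i$ be the number of breaks of $\xi_i$ in $[t_{i-1},t_i)$, where $t_{-1}:=0$. Let $t_i+g_i$ be its first break in $[t_i,n)$, or $n$ if there is none. Together with the earlier data, $(r_i,g_i)$ determines $t_i$. At a break $j\le t_i-C$ of $\xi_i$ we have $\|\xi q^j\|\ge\eta/2$, whence $\sum r_i\le C(T+D)$. We claim that
\begin{equation}\label{3}
\sum_i\log(1+g_i)\le\eps T+C_\eps D.
\end{equation}

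Let $Y$ consist of every $M$-th break of $\xi$ in $[0,n)$, and let $N_l$ be the number of $l$-intervals meeting $Y$. Put $R:=2K_0$, let $l\ge l_0(M)$ be a power of $R$, and consider the indices $i$ with $g_i>R^5l$. Their times $t_i$ are more than $R^4l$ apart, by $(*)$ applied to two centres and to the length $R^4l$. By $(*)$ applied to $\xi$ and $\xi_i$, the set $Y$ meets $t_i+[R^kl,K_0R^kl)$ for $k=0,1,2$. Two of these three points lie in the same $R^3l$-interval, but in different $l$-intervals. Thus there are at most $N_l-N_{R^3l}$ such indices. The sum of these numbers over $l$ is at most $3|Y|\le3T/(\eta^2M)$, which gives \eqref{3} for large $M$.

Assign to step $i$ the product of $e^{-\eps r_i}(1+g_i)^{-2}$ and the suprema of the three relevant functions $\omega_W$ over the three chosen cells. The sum of these quantities over all choices at one step is at most $C_\eps\Lambda^3$. Different steps use different intervals $W$. The required sum is therefore at most $e^{C\eps T+C_\eps D}\sum_{k\le D}(C_\eps\Lambda^3)^k$, and we may rename $\eps$.

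(iii) Take $s=s_1$ and $\omega_W=1$ in (ii).
\end{proof}

Let $k$ divide $L$. We call an $L$-interval \emph{crowded} for $\xi$ if its cost is at least $L/k^3$. For a union $I$ of $L$-intervals we put
\[
\Gamma_I(\xi):=\sum_{k\text{-intervals }I'\subset I}\min\set{1,T_{I'}(\xi)}+L\cdot\#\set{\text{crowded intervals in }I}.
\]

\begin{proposition}\label{p4}\mbox{}
\begin{itemize}
\item[\rm(i)] For every $\eps>0$ there is an integer $K\ge2$ such that $\log|\Omega|\le\eps T+C_\eps$ whenever $\Omega\subset[0,1]$ is $q^{-n}$-separated and $T_{[0,Kn)}\le T$ on $\Omega$.
\item[\rm(ii)] There is a constant $C_1=C_1(q)$ with the following property. Let $k\ge C_1$ divide $L$, and let $n\ge n_0(k,L)$ be a multiple of $L$. If $\Omega$ is $q^{-n}$-separated of diameter at most $1$, and $\Gamma_{[0,2n)}\le\Gamma\le n/(32k)-1$ on $\Omega$, then $\dep\Omega\le C_1(\Gamma+1)$.
\end{itemize}
\end{proposition}

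\begin{proof}
Suppose that a $q^{-n}$-separated set contains a tree of height $D$, and that $rD\le4n$. Choose a point in each leaf, and let $\xi_1,\ldots,\xi_r$ be uniformly distributed on these points. Let $\tau_i$ be uniform on $\set{0,\ldots,n}$, and form
\[
\zeta:=\sum_{i=1}^r\pm q^{-\tau_i}\xi_i
\]
with fair signs, all choices being independent. We claim that
\begin{equation}\label{4}
H(\lfloor q^{2n}\zeta\rfloor)\ge crD-C.
\end{equation}
As in \cite{Va}, put $H(Y;\rho):=\int_0^1H(\lfloor Y/\rho+t\rfloor)\,dt$. The difference $H(Y;\rho)-H(Y;2\rho)$ is an average of conditional entropies. Thus it is nonnegative, translation invariant and concave in the law of $Y$, and it does not decrease when an independent variable is added. It is at least $(\log2)/8$ if $Y$ is uniform on two points whose distance lies in $(\rho/4,\rho]$.

For a power $\rho$ of $2$, the nodes with $\rho/4<q^{-\tau_i}\Delta_\sigma\le\rho/2$ are disjoint. Let $p_\rho$ be the probability that $\xi_i$ lies in one of them. Then $p_\rho\le CD/n$ and $\sum_{\rho\ge q^{-2n}}p_\rho=D$. Matching the leaves of the two children of each such node, we obtain
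\[
H(\zeta;\rho)-H(\zeta;2\rho)\ge c(1-(1-p_\rho)^r)\ge crp_\rho .
\]
Summation gives \eqref{4}. Note also that the average of $T_I(\zeta)$ over the signs is at most $\sum_iT_I(q^{-\tau_i}\xi_i)$.

(i) We may assume that $T\ge1$ and that $n$ is large. By Proposition~\ref{p3}(iii) it suffices to exclude a tree of height $D=\lceil\eps'T\rceil$, for a given $\eps'\in(0,1)$. If there is one, then $D\le n+1$. For $r:=\lceil n/T\rceil$ we have $\eps'n\le rD\le4n$, $|\zeta|\le n$ and $\EE T_{[n,Kn)}(\zeta)\le rT\le3n/\eps'$.

Let $\theta>0$ be small. Since the harmonic series diverges, for large $K$ there is an $i\ge1$ such that $\EE T_{[l,K_0l)}(\zeta)\le\theta n/i$, where $l=K_0^in$. The sequence $E_j(\zeta)$, $l\le j<(K_0-1)l$, has on average at most $C\theta n/i$ nonzero terms. Its entropy is therefore at most
\[
C\frac{\theta n}{i}\log\frac{CK_0^{i}\,i}{\theta}\le Cn\theta\log\frac1\theta .
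\]
By Proposition~\ref{p2}(ii) it determines $\lfloor q^{2n}\zeta\rfloor$ up to two choices. This contradicts \eqref{4} if $\theta$ is small.

(ii) Suppose that there is a tree of height $D=\lceil C_1(\Gamma+1)\rceil$. Fix $\xi_0\in\Omega$ and form $\zeta$ from the differences $\xi_i-\xi_0$, with $r:=\lfloor n/(32k(\Gamma+1))\rfloor$. In view of \eqref{4}, it suffices to show that $H(\lfloor q^{2n}\zeta\rfloor)\le Cn/k$, with $C$ independent of $C_1$, $k$ and $L$.

Take the $k$-intervals in $[0,2n)$ on which $\xi_i$ or $\xi_0$ has cost at least $1$, and translate them by $\tau_i$. Let $R_i$ be the union of the $k$-intervals meeting these translates, and put $U:=[0,2n)\setminus\bigcup R_i$. Then
\[
H(U)\le2n/k,\qquad \EE T_U(\zeta)\le Cr(\Gamma+1)\le Cn/k.
\]
Let $w^U$ be the word on $[0,2n)$ that vanishes outside $U$ and has independent digits of mean $0.49$ on $U$. Its characteristic function has modulus at least $e^{-CT_U}$. Since $|\zeta|\le r$, Gibbs' inequality and \eqref{1} give
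\[
H(\lfloor q^{2n}\zeta\rfloor\mid U)\le C\,\EE T_U(\zeta)+\EE\log(Cr\cM(w^U)).
\]

The parts of the sets $R_i$ coming from crowded intervals have total size at most $Cr\Gamma\le Cn/k$. The remaining parts meet a fixed $L$-interval in sets whose sizes are independent and at most $CL/k^2$, with total mean at most $L/8$. By Chebyshev's inequality their sum exceeds $L/4$ with probability at most $C/k^2$. Thus, by adding on average $Cn/k$ positions to $U$, we obtain a set containing three quarters of each $L$-interval. Each added position divides $\cM$ by at most $3$. Since $0.51^{3/4}<1/G$, Proposition~\ref{p1} gives $\EE\log\cM(w^U)\le Cn/k$ for large $n$.
\end{proof}

For an $s$-interval $W=[m,m+s)$ we write $W^+:=[m,m+2s)$. The next proposition assigns to each frequency a price on $W$. There are few frequencies of low price, and yet the total price is much smaller than the cost.

\begin{proposition}\label{p5}
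For every $\eps>0$ there is a $\Lambda$ with the following property. For each function $\sigma:(0,1)\to\NN$ one can choose at random, among finitely many possibilities, a number $\delta\in(0,1)$, a multiple $s$ of $\sigma(\delta)$, and Borel functions $\pi_W:\RR\to[0,\delta s]$ indexed by the $s$-intervals, such that:
\begin{itemize}
\item[\rm(i)] if $W=[m,m+s)$ and $0\le t<\delta s$, then the part of $\set{\pi_W\le t}$ in any interval of length $q^{-m}$ meets at most $\Lambda e^t$ cells of $\cQ_{m+s}$;
\item[\rm(ii)] $\EE\sum_{W^+\subset[0,n)}\pi_W(\xi)\le\eps T_{[0,n)}(\xi)$ for all $\xi$ and $n$.
\end{itemize}
\end{proposition}

\begin{proof}
Assume $\eps<1$. Let $C_2:=C_\eps C_1\ge1$, with $C_\eps$ from Proposition~\ref{p3}(iii), and put $N_0:=\lceil C_2/\eps\rceil$. Starting with a large $k_1$, choose successively for $i=1,\ldots,N_0$
\[
N_i:=N_0k_i^3,\qquad\delta_i:=\frac{\eps}{N_i^2k_i^3},\qquad
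k_i\mid L_{i1}\mid s_{i1}\mid L_{i2}\mid\cdots\mid s_{iN_i}\mid k_{i+1},
\]
where each $s_{ij}$ is a sufficiently large multiple of $\sigma(\delta_i)$. Choose $i$, and then $j\le N_i$, uniformly at random, and put $(k,\delta,L,s):=(k_i,\delta_i,L_{ij},s_{ij})$. Set $\pi_W:=0$ where $T_{W^+}<N_0$, and elsewhere
\[
\pi_W:=\min\set{\delta s,\ 2\eps T_{W^+}+2C_2\Gamma_{W^+}}.
\]

(i) By $(*)$, the points of the given interval with $T_{W^+}<N_0$ meet at most two cells. The other points satisfy $T_{W^+}\le t/(2\eps)$ and $\Gamma_{W^+}\le t/(2C_2)$. After rescaling by $q^m$, Propositions~\ref{p3}(iii) and~\ref{p4}(ii) bound their $q^{-s}$-separated subsets by $C_\eps e^t$.

(ii) Fix $\xi$, count only costs inside $[0,n)$, and let $T$ be the total cost. If $T_{W^+}\ge\delta s/\eps$, then $\pi_W\le\eps T_{W^+}$. Hence
\[
\sum\pi_W\le4\eps T+2C_2{\sum}'\Gamma_{W^+},
\]
where the last sum runs over the $W$ with $N_0\le T_{W^+}<\delta s/\eps$. There are at most $2T/N_0$ of them.

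Let $Z_l$ be the sum of $\min\set{1,T_I}$ over the $l$-intervals $I$. Let $D_{ij}$ be the set of positions lying both in a crowded $L$-interval and in an $s$-interval of cost less than $\delta s/\eps$. Then
\[
{\sum}'\Gamma_{W^+}\le2(Z_k-Z_s)+4T/N_0+2k^3T_{D_{ij}}.
\]
The numbers $Z_l\le T$ decrease along our chain of divisors, so $\EE(Z_k-Z_s)\le T/N_0$. For $j<j'$, a crowded $L_{ij'}$-interval has at most a proportion $\delta k^3/\eps=N_i^{-2}$ of its cost in $D_{ij}$. Thus $T_{D_{ij}\cap D_{ij'}}\le T/N_i^2$, whence $\sum_jT_{D_{ij}}\le2T$ and $\EE(k^3T_{D_{ij}})\le2T/N_0$. This proves (ii) with $24\eps$ in place of $\eps$.
\end{proof}

\begin{proposition}\label{p6}
Let $w$ be a word on $[0,n)$ as in Proposition~\ref{p1}, and let $\varphi$ be the characteristic function of its value. For every $\eps>0$, $T\ge0$ and unit interval $I$,
\[
\int_{I\cap\set{T_{[0,n)}\le T}}|\varphi|^2\le C_{\eps,\mathcal A}\,e^{\eps T}q^{-n}.
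\]
\end{proposition}

\begin{proof}
It suffices to bound $\sum_\Omega|\varphi|^2$ for a $q^{-n}$-separated subset $\Omega$ of the domain. Apply Proposition~\ref{p5}, choosing $\sigma$ so that $L$ divides $s$, so that $\log\cM\le\delta s$ for words of length $s$, and so that $\dep_s\Omega\le\eps'T+1$. Splitting $\Omega$ into boundedly many parts, we may assume that one choice of the prices satisfies $\sum\pi_W\le\eps T$ on $\Omega$.

For $W^+\subset[0,n)$ put $\omega_W:=|\varphi_W|^2e^{-2\pi_W}$, where $\varphi_W$ is the characteristic function of $X_W$. For the remaining $W$ put $\omega_W:=q^{-s}$. By Proposition~\ref{p5}(i) and \eqref{1}, the hypothesis of Proposition~\ref{p3}(ii) holds with the constant $C\Lambda$. Hence
\[
\sum_\Omega|\varphi|^2\le q^{5s}e^{3\eps T}(C_\eps\Lambda^3)^{\eps'T+2}.
\]
Since $\Lambda$ does not depend on $\sigma$, we can choose $\eps'$ so that this is at most $Ce^{4\eps T}$.
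\end{proof}

\section{An entropy inequality}\label{s4}

In this section $w$ is an \emph{arbitrary} random word on $[0,n)$. Let $f$ be the density of $X$ plus an independent uniform variable on $[0,1]$. Put $u:=\sqrt f$, and define the \emph{energy}
\[
\cE:=\int T_{[0,n)}|\hat u|^2\asymp\sum_{0\le j<n}\|u-u(\cdot+q^j)\|_2^2 .
\]
For a set $I$ of positions and a random variable $\Theta$, the \emph{deficiency} is
\[
\cD(I\mid\Theta):=\EE|I|\log2-H(w_I\mid\Theta);
\]
here $I$ may depend on $\Theta$. Deficiency is nonnegative, increases under conditioning and satisfies the chain rule. If $U$ is a subset of an interval $W$, let $\cM_W(U)$ be the maximum of $1$ and $\cM$ of the word that is uniform on $U$ and zero on $W\setminus U$.

\begin{proposition}\label{p7}
For every $\eps>0$ and $\sigma:(0,1)\to\NN$ there is a constant $C$ with the following property. For all $n$ and $w$ there are a number $\delta$, a multiple $s$ of $\sigma(\delta)$, and events $\cG_W$, determined by $\lfloor X\rfloor$ and indexed by the $s$-intervals $W\subset[0,n)$, such that
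\begin{equation}\label{5}
\sum_W\delta s\,\PP(\cG_W)\le\eps\cE,
\end{equation}
and such that every random set $U\subset[0,n)$, coupled with $w$ in any way, satisfies
\begin{equation}\label{6}
n\chi-H(\lfloor X\rfloor)\le\cD(U\mid U,w_{U^c})+\sum_W\EE\bigl[1_{\cG_W}\log\cM_W(U\cap W)\bigr]+\eps\cE+C.
\end{equation}
\end{proposition}

\begin{proof}
By Proposition~\ref{p5} we can fix prices with $\sum_W\int\pi_W|\hat u|^2\le\eps\cE$. Replacing $\sigma$ by a multiple, we may assume that $s$ and $\delta s$ are large in terms of $\eps$ and $\Lambda$. In this proof the constants $C$ depend only on $q$; it suffices to obtain the result with $C\eps$ in place of $\eps$.

For $m\ge0$ divisible by $s$, let $Y_m$ be $X$ plus independent uniform variables on $[0,1],[0,q^s],\ldots,[0,q^m]$. Let $f_m=u_m^2$ be its density. We have $h(Y_m)=H(\lfloor q^{-m}X\rfloor)+m\chi+O(1)$, so that
\begin{equation}\label{7}
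n\chi-H(\lfloor X\rfloor)=\sum_W\bigl(h(Y_{m+s})-h(Y_m)\bigr)+O(s).
\end{equation}
The sum is over $W=[m,m+s)$ with $s\le m\le n-3s$. For the other $W$ we put $\cG_W:=\emptyset$. Fix an interval $W$ occurring in \eqref{7}. We will use the fact that $\|\sqrt g-\sqrt{g'}\|_2^2$ is subadditive in $(g,g')$, and hence decreases under convolution.

\smallskip
\emph{Step 1.} Put $\cE_W:=\int T_{[m-s,m+3s)}|\hat u|^2$. If $s$ is large in terms of $M$, then
\begin{equation}\label{8}
\|u_m-u_m(\cdot+z)\|_2^2\le C\cE_W/M\qquad(|z|\le q^{m+s}).
\end{equation}
Indeed, for $|\xi|\le q^{s-m}$ we have $\min\set{1,|\xi q^{m+s}|^2}\le CT_{[m-s,m+3s)}(\xi)/M$. This follows from the term $j=m+2s$ if $|\xi|\le q^{-m-2s}/2$, and from Proposition~\ref{p2}(i) otherwise. By Plancherel's theorem and the monotonicity just mentioned, these frequencies contribute at most $C\cE_W/M$.

For $0<z\le q^{m-s}$, the densities $f_m$ and $f_m(\cdot-z)$ consist of a common part plus $zq^{-m}g$ and $zq^{-m}g(\cdot-q^m)$ respectively, where $g$ is a convolution of $f$ with a probability measure. Thus $\|u_m-u_m(\cdot-z)\|_2^2\le Cq^{-s}\cE_W$. Averaging over $z$ gives the same bound for $\int_{|\xi|>q^{s-m}}|\hat u_m|^2$, and \eqref{8} follows.

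\smallskip
\emph{Step 2.} Fix an even probability density $\Psi(x)\asymp(1+|x|)^{-4}$ with $\hat\Psi$ supported in $[-1,1]$, and put $\Psi_m(x):=q^{-m}\Psi(q^{-m}x)$. Define
\[
f^*:=f*\Psi_{m+s},\qquad\rho:=\frac{f*\Psi_m}{f^*},\qquad p(t):=\int_{\set{\rho>e^t}}f*\Psi_m .
\]
The function $\log f^*$ varies by $O(1)$ over distances $O(q^{m+s})$, and $\log\rho$ does so over distances $O(q^m)$. In particular
\begin{equation}\label{9}
\PP(\rho(Y)>e^{t+C})\le Cp(t)\qquad\text{if }Y=X+O(q^m).
\end{equation}
We claim that, for some $t_0=t_0(\Lambda)\ge1$,
\begin{equation}\label{10}
p(t)\le4\int_{\set{\pi_W>t/2}}|\hat u|^2\qquad(t_0\le t<2\delta s).
\end{equation}

Take a smooth $\vartheta\ge0$, supported in $[-1,1]$, whose integer translates add up to $1$. Define $v_k$ by $\hat v_k(\xi)=\hat u(\xi)\vartheta(q^{m+s}\xi-k)$. Parseval's identity for Fourier series and the Cauchy--Schwarz inequality give $\sum_k|v_k|^2\le Cf^*$ pointwise. Call $k$ cheap if $\pi_W\le t/2$ somewhere on the support of $\vartheta(q^{m+s}\xi-k)$, and let $v$ be the sum of the cheap $v_k$. Then $\|u-v\|_2^2$ is at most the integral in \eqref{10}.

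We have $p(t)=\int bu^2$, where $b:=1_{\set{\rho>e^t}}*\Psi_m$ satisfies $0\le b\le1$ and has spectrum in $[-q^{-m},q^{-m}]$. Divide the indices into groups of $\lceil q^s\rceil$ consecutive integers. Each group has at most $C\Lambda e^{t/2}$ cheap indices, and it is orthogonal in $L^2(b\,dx)$ to all but $C$ other groups. Hence
\[
\int b|v|^2\le C\Lambda e^{t/2}\int bf^*\le C\Lambda e^{t/2}\int_{\set{\rho>e^t}}f^*\le C\Lambda e^{-t/2}p(t).
\]
For $t\ge t_0$ this is at most $p(t)/4$, and \eqref{10} follows. Since $p$ is decreasing,
\begin{equation}\label{11}
\int_{t_0}^{3\delta s}p(t)\,dt+\delta s\,p(2\delta s)\le C\int\pi_W|\hat u|^2 .
\end{equation}
Put $\lambda:=\log\rho(X_{[m,n)})$ and $\cG_W:=\set{\log\rho(\lfloor X\rfloor)>5\delta s/2}$. This event contains $\set{\lambda>3\delta s}$. Now \eqref{5} follows from \eqref{9} and \eqref{11}.

\smallskip
\emph{Step 3.} We have $h(Y_{m+s})-h(Y_m)=\EE\log R$, where $R:=f_m(Y_m)/f_{m+s}(Y_{m+s})$. Since $f_m\le Cf*\Psi_m$, for any constant $C_0$ there is a number $t_1=t_0+O(1)$ such that
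\[
\log R\le\min\set{\log R,t_1}+\log^+\frac{f^*(Y_{m+s})}{C_0f_{m+s}(Y_{m+s})}+(\lambda-t_0-C_0)_+ .
\]
Recall that $f_{m+s}(z)$ is the mean of $f_m$ on $[z-q^{m+s},z]$, and note that
\[
x\min\set{\log x,t_1}-x+1\le Ct_1(\sqrt x-1)^2 .
\]
The expectation of the first term is therefore at most $Ct_1$ times the integral over $z$ of the variance of $u_m$ on this interval. By \eqref{8} it is at most $Ct_1\cE_W/M$.

For the second term we use $f^*(z)\le C\sum_{i\in\ZZ}(1+|i|)^{-4}f_{m+s}(z+iq^{m+s})$. If $C_0$ is large, this gives
\[
f_{m+s}\log^+\frac{f^*}{C_0f_{m+s}}\le\sum_i(1+|i|)^{-4}\bigl(u_{m+s}(\cdot+iq^{m+s})-u_{m+s}\bigr)^2 .
\]
By \eqref{8} and the triangle inequality the integral is at most $C\cE_W/M$. Applying \eqref{9} and \eqref{11} to the third term, and taking $M\ge t_1/\eps$, we conclude that
\begin{equation}\label{12}
h(Y_{m+s})-h(Y_m)\le\EE(\lambda-3\delta s)_++C\int\pi_W|\hat u|^2+C\eps\cE_W .
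\end{equation}

\smallskip
\emph{Step 4.} Condition on $U$, $w_{U^c}$ and $w_{[m+s,n)}$. Let $\EE_0$ denote expectation when $w_{U\cap W}$ is uniform, and put $\lambda':=(\lambda-3\delta s-\log\cM_W(U\cap W))_+$. Under $\EE_0$, the variable $X_{[m,n)}$ falls into any interval of length $q^m$ with probability at most $q^{-s}\cM_W(U\cap W)$. Hence $\EE_0e^{\lambda'}\le1+C\beta$, where
\[
\beta:=q^{-m-s}\int\rho(y)\,1\set{\rho(y)>e^{2\delta s},\ |y-X_{[m+s,n)}|\le Cq^{m+s}}dy .
\]
Since $q^{-m-s}\PP(|y-X_{[m+s,n)}|\le Cq^{m+s})\le Cf^*(y)$, we have $\EE\beta\le Cp(2\delta s)$. Gibbs' inequality now yields
\begin{align*}
\cD(U\cap W\mid U,w_{U^c},w_{[m+s,n)})\ge{}&\EE(\lambda-3\delta s)_+\\
&-\EE\bigl[1_{\cG_W}\log\cM_W(U\cap W)\bigr]-Cp(2\delta s).
\end{align*}
By the chain rule the left-hand sides add up to at most $\cD(U\mid U,w_{U^c})$. Together with \eqref{7}, \eqref{11} and \eqref{12}, this proves \eqref{6}.
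\end{proof}

\section{Proof of Theorem~\ref{t1}}\label{s5}

Put $r:=3/16$. The argument depends on the numerical inequalities
\begin{equation}\label{13}
\log_2G=0.6942\ldots<1-2r(1-r)=\tfrac{89}{128}<H_2(r)=0.6962\ldots,
\end{equation}
where $H_2$ is the binary entropy function. Choose $\gamma>0$ with $89/128-2\gamma>\log_2q$. Then choose $\ell\ge3d/\gamma$ so large that at least $q^\ell$ words of length $\ell-3d$ have at most $r\ell-d$ ones. For $i=0,1,2$ let $S_i$ consist of the integers whose residues modulo $\ell$ lie in $[id,(i+1)d)$. In the rest of the proof $n$ is a multiple of $\ell$, and
\[
A(n):=[0,n)\setminus S_0 .
\]

Given $K$, let $\cC$ be the set of words on $[0,Kn)$ that vanish on $A(n)$ and on $[n,Kn)\cap(S_0\cup S_1)$, and that have at most $r\ell-d$ ones outside $S_2$ in each $\ell$-interval of $[n,Kn)$. Addition of words modulo $2$ is denoted by $\oplus$.

\begin{proposition}\label{p8} There are a real number $p>2$ and an integer $K\ge2$ with the following properties.
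\begin{itemize}
\item[\rm(i)] Let $A$ be $A(n)$ or $A(n)\setminus S_1$. The uniform word on $A$ satisfies $\sum_i\PP(\lfloor X\rfloor=i)^p\le Cq^{-n(p-1)}$. Every random word on $A$ satisfies
\[
n\chi-H(\lfloor X\rfloor)\le\frac p{p-1}\cD(A)+C.
\]
\item[\rm(ii)] Let $\psi\in C_c^\infty(\RR)$ have integral zero, and put $g(y):=q^n\EE\psi(y-X)$ for the uniform word on $A(n)$. Then $\int|g|^2\le C_{\psi,B}\,q^nn^{-B}$ for every $B$.
\item[\rm(iii)] Let $v$ be a fixed word, and let $e,e'$ be independent and uniform on $\cC$. The values of $v\oplus e$ and $v\oplus e'$ differ by at most $R$ with probability at most $C_Rq^{-Kn}$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) By Proposition~\ref{p2}(iii), the digits in $S_2$ contribute a factor at most $Ce^{-cT_{[0,n)}}$ to $|\varphi|^2$. Applying Proposition~\ref{p6} to the other digits, we get
\begin{equation}\label{14}
\int_{I\cap\set{T\le T_{[0,n)}<T+1}}|\varphi|^2\le Ce^{-cT}q^{-n}
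\end{equation}
for all unit intervals $I$. By Proposition~\ref{p3}(i),(ii), with $\omega_W=1$ and $s$ fixed, the domain has measure at most $Ce^{CT}q^{-n}$. H\"older's inequality gives $\int_{-1}^1|\varphi|^{p/(p-1)}\le Cq^{-n}$ for some $p>2$. The first assertion follows from the Hausdorff--Young inequality, applied to the law of $X$ convolved with $\Psi$.

For the second, let $\mu_i$ be the probabilities just estimated. For any random word, Gibbs' inequality gives $\cD(A)\ge-H(\lfloor X\rfloor)-\EE\log\mu_{\lfloor X\rfloor}$ and $H(\lfloor X\rfloor)+p\,\EE\log\mu_{\lfloor X\rfloor}\le\log\sum\mu_i^p$. Combine the two.

(ii) Use Plancherel's theorem and \eqref{14}. For $|\xi|<q^{-n/2}$ and for $|\xi|>n$, the smallness of $\hat\psi$ gives the result. For the other $\xi$, Proposition~\ref{p2}(i) applies to $c\log n$ disjoint intervals with $l\ge\sqrt n$. Hence $T_{[0,n)}(\xi)/\log n\to\infty$ uniformly in this range.

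(iii) The digits in $[0,n)\cap S_0$ and in $[n,Kn)\cap S_2$ are fair and independent, and contribute a factor at most $Ce^{-cT_{[0,Kn)}}$ to $|\varphi|^2$. Here $c$ does not depend on $K$. Choose $K$ by Proposition~\ref{p4}(i) with $\eps=c/3$. The set $[0,1]\cap\set{T_{[0,Kn)}\le T}$ meets at most $Ce^{\eps T}$ cells of $\cQ_n$. By Proposition~\ref{p6}, the factor coming from the other digits has integral at most $Ce^{\eps T}q^{-Kn}$ over the part of this set in each cell. Summing over $T$ gives $\int_{-1}^1|\varphi|^2\le Cq^{-Kn}$, and Fej\'er's kernel gives the assertion.
\end{proof}

Let $\cM_N$ be the maximum of $\cM$ over the uniform words of length at most $N$. We do not yet know that it is bounded. The next proposition says that, among the words with nearly the same value, the least significant digits cannot concentrate on a small set.

\begin{proposition}\label{p9}
Let $N$ be large, and let $n_0$ be the largest multiple of $\ell$ not exceeding $\sqrt N$. Let $\cW$ be a set of words on $[0,N)$ whose values lie in an interval of length $R$. If their restrictions to $A(n_0)$ form a proportion at most $\beta$ of all words on $A(n_0)$, then
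\[
|\cW|\le C_R\,\beta^{c}\cM_N(2/q)^N .
\]
\end{proposition}

\begin{proof}
Let $w$ be uniform on $\cW$, and define $\alpha$ by $|\cW|=e^{-\alpha}\cM_N(2/q)^N$. Then $\alpha\ge-C$. Put $\cD_n:=\cD(A(n))$. We will prove that
\begin{equation}\label{15}
\cD_n\le K^{-3}\cD_{Kn}+C(\alpha_++1)\qquad\text{whenever }Kn\le N.
\end{equation}
Since all deficiencies are at most $N$, iteration then gives $\log(1/\beta)\le\cD_{n_0}\le C(\alpha_++1)$, as required.

\smallskip
\emph{Step 1: a word of small energy.} Put $V_*:=[n,Kn)\setminus(S_0\cup S_1)$ and $S:=[n,Kn)\cap S_1$. For $V_*\subset V\subset V_*\cup S$, extend $w_V$ by zeros to $[n,Kn)$ and translate the positions by $-n$. Let $\cE(V)$ be the energy of this word. We claim that, for some $V$,
\begin{equation}\label{16}
\cE(V)\le C(\cD_{Kn}+1).
\end{equation}
Let $Y_V$ be $q^{-n}X_V$ plus an independent uniform variable on $[0,1]$. For $j\in S\setminus V$ put
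\begin{align*}
\kappa_j(V)&:=\cD(\set j\mid Y_V)+\cD(\set j\mid Y_{V\cup\set j})\\
&\phantom{:}=2\cD(\set j\mid Y_V)+h(Y_{V\cup\set j})-h(Y_V).
\end{align*}
Let $f^0,f^1$ be the densities of $Y_V$ restricted to the events $w_j=0$ and $w_j=1$. Since $(\sqrt t-\sqrt{1-t})^2\le C(1-H_2(t))$, the function $\sqrt{f^0}$ is within $C\sqrt{\kappa_j(V)}$ in $L^2$ of both $\sqrt{f^1}$ and its translate by $q^{j-n}$. It follows that the term corresponding to $j$ is at most $C\kappa_j(V)$, both in $\cE(V)$ and in $\cE(V\cup\set j)$.

Take independent uniform variables $\tau$ and $\tau_j$, $j\in S$, on $[0,1]$. Put $V:=V_*\cup\set{i:\tau_i<\tau}$ and $V_j:=V_*\cup\set{i:\tau_i<\tau_j}$. Then $V\setminus\set j$ has the same law as $V_j$. By the chain rule, telescoping, and Proposition~\ref{p8}(i),
\[
\sum_{j\in S}\kappa_j(V_j)\le2\cD_{Kn}+h(Y_{V_*\cup S})-h(Y_{V_*})\le4\cD_{Kn}+C.
\]
Now Proposition~\ref{p2}(iii) gives \eqref{16} on average. Fix such a set $V$, write $\cE:=\cE(V)$, and put
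\[
A:=A(n),\quad I:=V\cup([0,n)\cap S_0),\quad B:=[0,N)\setminus(A\cup I),\quad y:=\lfloor q^{-n}X_V\rfloor .
\]

\smallskip
\emph{Step 2: two bounds for deficiencies.} The value $X_{[Kn,N)}$ is confined to an interval of length $Cq^{Kn}$. Hence $H(w_{[Kn,N)})\le(N-Kn)\log(2/q)+\log\cM_N+C$, and the chain rule gives
\[
\cD(A\cup I\mid w_B)\le Kn\chi+\alpha+C .
\]
Since $\cD(A\mid w_B)\ge\cD_n$, it follows that
\begin{equation}\label{17}
\cD(I\mid w_A,w_B)\le Kn\chi+\alpha-\cD_n+C .
\end{equation}
The pair $(w_I,w_B)$ determines $\lfloor X_A\rfloor$ up to $C$ choices. By Proposition~\ref{p8}(i),
\[
\cD(A\mid w_I,w_B)\ge\cD_n+H(\lfloor X_A\rfloor)-C\ge n\chi-\frac{\cD_n}{p-1}-C .
\]
Similarly $w_B$ determines $y$ up to $C$ choices. Therefore
\begin{equation}\label{18}
\cD(I)+H(y)\le\cD(I\mid w_B)+C\le(K-1)n\chi+\alpha+\frac{\cD_n}{p-1}+C .
\end{equation}

\smallskip
\emph{Step 3: a second word.} For each $\delta$ choose an integer $\kappa$ so large that $\gamma^2\delta\sqrt\kappa$ exceeds a large absolute constant, and a multiple $L\ge\kappa/\delta$ of $\ell$. Call a subset of an $L$-interval \emph{large} if it has at least $(89/128-2\gamma)L$ elements. By Proposition~\ref{p1} there is a multiple $\sigma(\delta)$ of $L$ with the following property: if $\sigma(\delta)$ divides $s$, and $U$ is large in each $L$-interval of an $s$-interval $W$, then $\log\cM_W(U)\le\delta s$.

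Apply Proposition~\ref{p7} to the word of Step~1, with this $\sigma$ and with an $\eps$ to be chosen later. We translate the resulting $s$-intervals and $L$-intervals back to $[n,Kn)$. The events $\cG_W$ are determined by $y$.

Let $e$ be uniform on $\cC$ and independent of $w$. It is supported in $I$; put $v:=w_I\oplus e$. In every $L$-interval choose independently a uniform number $k\in[0,\kappa)$ and $k$ uniform positions. Reveal the digits of $e$ at these positions if the interval lies in a $W$ for which $\cG_W$ occurs. By \eqref{5}, on average at most $\eps\cE$ digits are revealed. Let $\Theta$ consist of $v,w_A,w_B,y$, the chosen positions and the revealed digits. Let $w'_I$ be a conditionally independent copy of $w_I$ given $\Theta$, and put
\[
e':=w_I'\oplus v\in\cC,\qquad U:=\set{j\in V:w_j=w_j'}.
\]
The values of $w_I$ and $w'_I$ differ by at most $R$.

Consider an $L$-interval in $W$, and condition on $\cG_W$. Both $e$ and $e'$ have at most $rL$ ones there. By concavity, the conditional mean of their Hamming distance given $\Theta$ is at most $2r(1-r)L$. Its conditional variance is at most $C\sum_{i,j}|\operatorname{Cov}(e_i,e_j\mid\Theta)|$.

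We bound the covariances by the usual pinning argument \cite{RT}. Fix the part of $\Theta$ that does not come from the choices in this interval. For independent uniform positions $i,j_1,\ldots,j_\kappa$, the chain rule for mutual information gives
\[
\sum_{k<\kappa}I(e_i;e_{j_{k+1}}\mid e_{j_1},\ldots,e_{j_k})\le\log2 .
\]
By Pinsker's inequality the average absolute covariance is at most $C/\sqrt\kappa$. By Chebyshev's inequality the distance exceeds $(2r(1-r)+\gamma)L$ with probability at most $\delta$. When it does not, $U$ is large in this interval, by \eqref{13}.

Adding a whole $L$-interval to $U$ divides $\cM_W$ by at most $2^L$. Hence
\[
\EE\bigl[1_{\cG_W}\log\cM_W(U\cap W)\bigr]\le2\delta s\,\PP(\cG_W),
\]
and \eqref{5}, \eqref{6} give
\begin{equation}\label{19}
\cD(U\mid U,w_{V\setminus U})\ge(K-1)n\chi-H(y)-3\eps\cE-C_\eps .
\end{equation}

\smallskip
\emph{Step 4: comparison.} Let $\PP_0$ be the uniform law on the triples $(v,w_I,w_I')$ with $w_I\oplus v,\,w_I'\oplus v\in\cC$. The relative entropy of our triple with respect to $\PP_0$ is
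\[
\mathcal R=\cD(I)+\log|\cC|-H(w'_I\mid v,w_I).
\]
We have $H(w_I\mid v,w_A,w_B)\ge\log|\cC|-\cD(I\mid w_A,w_B)$, and
\[
H(w'_I\mid v,w_I)\ge H(w_I\mid\Theta)\ge H(w_I\mid v,w_A,w_B)-\eps\cE-C .
\]
By \eqref{17} and \eqref{18} it follows that
\[
\mathcal R\le(2K-1)n\chi-H(y)+2\alpha-\frac{p-2}{p-1}\cD_n+\eps\cE+C .
\]

On the other hand, consider the digitwise difference $w_I-w_I'$. Its value is at most $R$ in modulus, so by Proposition~\ref{p8}(iii) its relative entropy is at least $Kn\chi-C$. It determines $U$ and $w_{V\setminus U}$. Conditionally on it, $w_U$ is uniform under $\PP_0$. The chain rule and \eqref{19} give
\[
\mathcal R\ge(2K-1)n\chi-H(y)-3\eps\cE-C_\eps .
\]
Thus $\frac{p-2}{p-1}\cD_n\le2\alpha+4\eps\cE+C_\eps$. The numbers $p$ and $K$ and the constant in \eqref{16} do not depend on $\eps$, so a small $\eps$ gives \eqref{15}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
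Let $w$ be the uniform word on $[0,N)$, and let $\psi\in C_c^\infty(\RR)$ have integral zero. We first show that
\begin{equation}\label{20}
\sup_x|q^N\EE\psi(x-X)|\le C_\psi N^{-2}\cM_N .
\end{equation}
Put $n:=n_0$ and $A:=A(n)$, and take $g$ from Proposition~\ref{p8}(ii). Then
\[
q^N\EE\psi(x-X)=q^{N-n}\EE g(x-X_{A^c}).
\]
Let $E$ be the union of the intervals $[i,i+1)$, $i\in\ZZ$, on which $\sup|g|>n^{-4}$. Since $g$ is supported in an interval of length $Cq^n$, the event $x-X_{A^c}\notin E$ contributes at most $Cn^{-4}\cM_N$.

By Proposition~\ref{p8}(ii), applied to $\psi$ and $\psi'$, the set $E$ has measure $O(q^nn^{-B})$ for every $B$. If $x-X_{A^c}\in E$ and $\psi(x-X)\ne0$, then $X_A$ lies within bounded distance of $E$. By Proposition~\ref{p8}(i) and H\"older's inequality, the words on $A$ with this property form a proportion $O(n^{-B})$ for every $B$. Proposition~\ref{p9} bounds the contribution of this event by $CN^{-2}\cM_N$, and \eqref{20} follows.

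Fix $\phi\in C_c^\infty(\RR)$, nonnegative, positive on $[-1,1]$ and of integral one. Put $F_N(x):=q^N\EE\phi(q^Nx-X)$. Then $F_{N+1}(x)-F_N(x)=q^N\EE\psi(q^Nx-X)$, where
\[
\psi(t):=\tfrac q2\bigl(\phi(qt)+\phi(qt-1)\bigr)-\phi(t)
\]
has integral zero. Hence
\[
\|F_{N+1}-F_N\|_\infty\le CN^{-2}\cM_N\le CN^{-2}\max_{k\le N}\|F_k\|_\infty .
\]
It follows that $\|F_N\|_\infty$ and $\cM_N$ are bounded, and that $F_N$ converges uniformly. The limit $F$ is a continuous density of $\nu_q$. By \eqref{20} again, $q^N\EE\phi_1(q^Nx-X)\to F(x)\int\phi_1$ uniformly for every $\phi_1\in C_c^\infty(\RR)$. Approximating $1_I$ from above and below gives (ii).

Next we prove positivity. The equation $F(x)=\frac q2(F(qx)+F(qx-1))$ shows that if $x$ is a zero of $F$, then so are $qx$ and $qx-1$. Suppose that $F$ has a zero in the interior of $J$. Then, for small $\tau>0$, the compact set $Z$ of zeros in $J_\tau:=[\tau,1/(q-1)-\tau]$ is nonempty. Since $F$ is positive on some interval, it is positive on all images of that interval under compositions of the maps $x/q$ and $(x+1)/q$. Thus $Z$ is uniformly porous, and its upper box dimension $\Delta$ is less than $1$.

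Because $q<G$, both $qx$ and $qx-1$ lie in $J_\tau$ when $x\in[1/(q^2-1),q/(q^2-1)]$ and $\tau$ is small. Every point of $J_\tau$ reaches this interval in a bounded number of steps without leaving $J_\tau$. Consequently each $x\in Z$ has at least $ce^{cn}$ prefixes of length $n$ in the subshift of sequences all of whose tails have values in $Z$. This subshift carries an ergodic measure of entropy $\mathfrak h\ge\chi\Delta+c$. By the theorem of Jordan and Rapaport \cite{JR}, under exponential separation the projection of an ergodic measure of entropy $\mathfrak h$ has dimension $\min\set{1,\mathfrak h/\chi}$. This exceeds $\Delta$, although the projection is supported in $Z$. The contradiction proves (i).

Finally, let $\eps>0$. By (i) and (ii), $\mathcal N_n(x,[0,\eps])>0$ for all large $n$, uniformly on compact subsets of the interior of $J$. This is the first part of (iii). Writing a large number $t$ as $q^nx$ with $1/q\le x\le1$, we see that $[t-\eps,t]$ meets the spectrum. Hence $y_{k+1}-y_k\to0$.
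\end{proof}

\begin{corollary}
Let $q$ be as in Theorem~\ref{t1}, let $x$ be an interior point of $J$, and let $b_1\ldots b_k$ be any block of digits. For every sufficiently large $n$, some expansion $(c_i)$ of $x$ satisfies $c_{n+1}\ldots c_{n+k}=b_1\ldots b_k$.
\end{corollary}

\begin{proof}
Apply parts (i) and (ii) with $I=\sum_{i=1}^kb_iq^{-i}+q^{-k}J$.
\end{proof}

\begin{remarks}\mbox{}
\begin{itemize}
\item[\rm(i)] Together with the Example, Theorem~\ref{t1} solves the problem of Erd\H os, Jo\'o and Komornik for all algebraic $q\in(1,2)$ with no overlaps: the gaps tend to zero if and only if $q<G$. The proof does not cover transcendental bases or bases with overlaps.
\item[\rm(ii)] The bound $G$ is sharp for positivity and for part (iii). For continuity and for part (ii), the proof works for $q<2^{89/128}=1.619\ldots$ and is limited by \eqref{13}. We do not know whether these two statements hold for all algebraic $q<2$ with no overlaps.
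\end{itemize}
\end{remarks}

\end{document}
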